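\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}

\newcommand{\cW}{\mathcal W}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cG}{\mathcal G}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\e}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\wa}{\mathsf a}
\newcommand{\wb}{\mathsf b}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\vol}{vol}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\newtheorem{coralph}[theoalph]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Twisted blenders and robust minimality]{Twisted blenders and robust minimality\\ in any center dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
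\subjclass[2020]{Primary: 37D30. Secondary: 37D20, 37C20.}

\begin{abstract}
We give a criterion for the robust minimality of strong foliations which allows a center bundle of any dimension, with expanding or mixed behaviour. As an application, minimality of the strong foliations is $C^\infty$ open and dense among transitive Anosov diffeomorphisms. The same holds inside a $C^1$ open and dense set of volume preserving partially hyperbolic diffeomorphisms. No bunching, and no domination inside the center, is assumed.
\end{abstract}

\maketitle

\section{Introduction}

A foliation is \emph{minimal} if all its leaves are dense. For a foliation that is invariant and expanded by a diffeomorphism, this is a strong form of indecomposability: the iterates of any piece of leaf fill the manifold, so the diffeomorphism is topologically mixing. One would like to know when minimality survives perturbations, and whether this is the rule or the exception.

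The unstable foliation of a transitive Anosov diffeomorphism is always minimal. Beyond this case, C. Bonatti, L. D\'iaz and R. Ures \cite{BDU} found open sets of partially hyperbolic diffeomorphisms with minimal strong foliations in dimension three. Later E. Pujals and M. Sambarino \cite{PS} gave a criterion in any dimension, based on their SH property. Applied to the strong unstable foliation, it requires orbits along which the whole center is contracted. It therefore says nothing about Anosov diffeomorphisms with a weak unstable direction, a case raised in \cite{BDU,GMK,NH}. L. P. Pi\~neyr\'ua \cite{Pi} introduced the SH-Saddle property, which allows mixed center behaviour, and used it to prove robust transitivity. He asked for a criterion of robust minimality in that setting \cite[Question 1]{Pi}.

Much more is now known when the center is one dimensional. A. Avila, S. Crovisier and A. Wilkinson \cite{ACW2} considered $C^{1+}$ Anosov diffeomorphisms with such a center. They proved that minimality is $C^1$ open among them when the strong bundles are not jointly integrable, and announced a density theorem. With A. Eskin, R. Potrie and Z. Zhang they also announced that minimality always holds on $\mathbb T^3$. S. Crovisier and R. Potrie \cite{CP} proved, again for one dimensional center, that $C^1$ open and densely a partially hyperbolic diffeomorphism is Anosov, has a trapping region, or has two minimal strong foliations. These arguments use that the local stable saturation of a strong unstable leaf has codimension one, so that other leaves can cross it.

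In this article we treat centers of arbitrary dimension. Let $M$ be a closed connected manifold. We say that $f$ has a \emph{strong unstable bundle} if it has a dominated splitting $TM=E^{cs}\oplus E^{uu}$ with $E^{uu}\neq 0$ uniformly expanded. This bundle is tangent to a foliation $\cW^{uu}_f$, and it persists under perturbation. Strong stable bundles $E^{ss}$ and foliations $\cW^{ss}_f$ are defined by means of $f^{-1}$, and $f$ is \emph{partially hyperbolic} if it has both. We call $\cW^{uu}_f$ \emph{robustly minimal} if, for some finite $r_0$, the foliation $\cW^{uu}_g$ is minimal for all $g$ in a neighbourhood of $f$ in $\Diff^{r_0}(M)$.

\begin{theoalph}\label{A}
Let $k\geq1$. Among the $C^\infty$ transitive Anosov diffeomorphisms of $M$ with a strong unstable bundle of dimension $k$, those for which $\cW^{uu}$ is robustly minimal form a $C^\infty$ open and dense set.
\end{theoalph}

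By symmetry the same holds for $\cW^{ss}$. For instance, every hyperbolic toral automorphism with a splitting $E^{ss}\oplus E^{ws}\oplus E^{wu}\oplus E^{uu}$ is a $C^\infty$ limit of diffeomorphisms with two robustly minimal strong foliations. The automorphism may be reducible or have complex eigenvalues.

Uniform hyperbolicity is not essential. A partially hyperbolic diffeomorphism is \emph{accessible} if any two points are joined by a path made of arcs in leaves of $\cW^{ss}$ and $\cW^{uu}$. It is \emph{stably accessible} in $\Diff^\infty_{\vol}(M)$ if all nearby elements of this space are accessible.

\begin{theoalph}\label{B}
Let $f\in\Diff^\infty_{\vol}(M)$ be partially hyperbolic and stably accessible, with all Lyapunov exponents nonzero on a set of positive volume. Then $f$ is a $C^\infty$ limit of volume preserving diffeomorphisms for which both $\cW^{ss}$ and $\cW^{uu}$ are robustly minimal.
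\end{theoalph}

Robustness here includes perturbations that do not preserve volume. The hypotheses hold on a $C^1$ open and dense set of volume preserving partially hyperbolic diffeomorphisms, by \cite{DW}, \cite[Theorem A$'$]{ACW1} and the density of smooth conservative maps \cite{Ze}. This gives the following.

\begin{coralph}
The space of $C^\infty$ volume preserving partially hyperbolic diffeomorphisms of $M$ contains a $C^1$ open and dense set in which robust minimality of both strong foliations is $C^\infty$ open and dense.
\end{coralph}

Both theorems come from one criterion, Theorem \ref{criterion}. Its hypothesis, a \emph{global twisted blender}, is a strong form of the SH-Saddle property together with two open conditions on the derivative. The criterion answers Pi\~neyr\'ua's question in the $C^{r_0}$ topology, where $r_0$ depends only on the rates of expansion and contraction. We do not obtain the $C^1$ robustness in terms of which he stated it.

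The criterion is proved by filling the closure of a leaf with one unstable direction at a time. We take two nearby copies of a finite configuration of leaves and let them drift apart by a prescribed amount, which gives a longer configuration. The use of a topological drift for this problem is due to \cite{ACW2}. Measure theoretic drift arguments, based on quantitative non-integrability, appear in \cite{Ka,EPZ,BEFR}. Here the codimension one crossing is replaced by a linear condition on the infinitesimal separations between leaves. We also control the time at which each configuration appears, and this yields density of each leaf rather than density of its orbit. The blenders (a notion due to Bonatti and D\'iaz \cite{BD}) are created by random perturbations, following an idea of \cite{MS,ACW1} which is also the one proposed in \cite{ACW2} for one dimensional center.

Two questions remain open.

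\medskip
\noindent\textbf{Question 1.} \emph{Is minimality in Theorem \ref{A} valid on a $C^1$ open and dense set of $C^2$ diffeomorphisms?}

\medskip
\noindent\textbf{Question 2.} \emph{Can the hypothesis on the exponents be removed from Theorem \ref{B}?}

\subsection*{Organization of the paper}
Section \ref{sopen} defines twisted blenders and shows that they persist. Section \ref{scriterion} contains the criterion. Section \ref{srandom} develops the random perturbations. Section \ref{sproof} constructs twisted blenders and proves Theorems \ref{A} and \ref{B}.

\section{Twisted blenders are $C^{r_0}$ open}\label{sopen}

\subsection{Preliminaries}
Let $d=\dim M$, and let $f$ have a strong unstable bundle of dimension $k$. The letters $c,C$ denote positive constants which may change from line to line. Fix a metric, a number $\lambda<1$ and a thin cone field around $E^{uu}$ such that every $g$ close to $f$ preserves the cone field and expands its vectors by more than $\lambda^{-1}$. A \emph{$uu$-disk} is a $k$-dimensional disk tangent to this cone field. We write $\cW^{uu}_g(x,\varrho)$ for the open ball of radius $\varrho$ in the leaf of $x$. The following facts are classical \cite{HPS,BDV}, with uniform constants on a $C^2$ neighbourhood of $f$.
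\begin{itemize}
\item[(P1)] If $P$ is a disk of radius $\varrho\leq1$ centered at $x$ and $g^{-n}(P)$ is a $uu$-disk, then $P$ is $Ce^{-cn}$ close to $\cW^{uu}_g(x,\varrho)$. The latter depends H\"older continuously on $x$.
\item[(P2)] Strong unstable leaves have bounded curvature. Forward iterates of $uu$-disks of bounded curvature have bounded curvature and bounded distortion of volume.
\end{itemize}
Fix an integer $r\geq 2$ with $\|Df\|\,\|Df^{-1}\|\,\lambda^r<1$, and put $r_0=r+3$. From now on $f$ is at least $C^{r_0}$.

A \emph{horseshoe} is an infinite, transitive, locally maximal, totally disconnected hyperbolic set $\Lambda$. We denote its continuation by $\Lambda_g$ and its unstable dimension by $u$. Thus $k\leq u<d$.

\begin{df}\label{narrow}
A horseshoe is \emph{narrow} if it has a dominated splitting into lines $E_1\oplus\dots\oplus E_d$, and there are numbers $\chi_1>\dots>\chi_d$, $\eta>0$ and $\beta\in(\chi_1-r\chi_k,\chi_d)$ such that:
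\begin{enumerate}
\item for some H\"older norm, $\big|\log\|Df|_{E_j}\|-\chi_j\big|<\eta$ for all $j$;
\item the numbers $0,\chi_1,\dots,\chi_d$ are more than $2\eta$ apart;
\item $|\chi_j-\alpha\cdot\chi-\beta|>(r+2)\eta$ for all $j$ and all $\alpha\in\N^k$ with $0\leq|\alpha|\leq r$, where $\alpha\cdot\chi=\sum_{l\leq k}\alpha_l\chi_l$.
\end{enumerate}
\end{df}

This is an open condition. Put $F_i=E_1\oplus\dots\oplus E_i$. For $k\leq i\leq u$, the bundle $F_i$ extends to the unstable manifolds of $\Lambda$ and is tangent to an invariant foliation $\cW^i$ of them, with $\cW^k=\cW^{uu}$ and $\cW^u=W^u$. The local leaves vary continuously in the $C^{r+2}$ topology with the point and with the diffeomorphism. By the $C^r$ section theorem \cite{HPS}, each $\cW^i$ is a $C^2$ foliation of $W^u_{loc}(x)$, continuously in $x\in\Lambda$.

\subsection{Jacobi fields}
Let $\Lambda$ be narrow and fix $k\leq i<u$. For $x\in\Lambda$ use coordinates
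$$(t,t',v)\in F_k\oplus(E_{k+1}\oplus\dots\oplus E_i)\oplus(E_{i+1}\oplus\dots\oplus E_d)=T_xM,$$
and declare the lines $E_j$ orthogonal. Take a continuous family of charts $\psi_x$, tangent to the identity at $0$, which send $\{v=0\}$ into $\cW^i(x)$ and $\{t'=0,v=0\}$ into $\cW^{uu}(x)$. If $x'\in\Lambda$ is close to $x$, then $\cW^i_{loc}(x')$ is a graph $v=\Phi(t,t')$. We measure its separation from the strong unstable leaf of $x$ by
$$J_{x,x'}(t)=\Phi(t,0),\qquad |t|\leq\rho_0 .$$

In these charts write $f=(f_1,f_2)$, where $f_2$ is the $v$-component. Then $f_2(t,t',0)=0$ and $f_1(t,0,0)=(\sigma_x(t),0)$ for an expanding map $\sigma_x$. The graph $\Phi'$ of the pair $(fx,fx')$ satisfies $\Phi'(f_1(t,0,J))=f_2(t,0,J)$, where $J=J_{x,x'}(t)$. Taylor's formula in the variable $J$ gives $J_{fx,fx'}=\cL J_{x,x'}$, where
\begin{equation}\label{recursion}
(\cL J)(\sigma_x(t))=\big(\partial_vf_2(t,0,0)+\mathcal E(t)\big)J(t)
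\end{equation}
and $\|\mathcal E\|_{C^r}\leq C(\|\Phi\|_{C^{r+1}}+\|\Phi'\|_{C^{r+1}})$. So $\mathcal E\to0$ as $d(x,x')\to0$. For $\mathcal E=0$, the operator $\cL$ is the action of $Df$ on sections of $TM/F_i$ along $\cW^{uu}$.

Let $J$ be of class $C^{r-1,1}$, and rescale its domain to the unit ball. Its Taylor polynomial of degree $r-1$ at $0$ is a sum of monomials $t^\alpha v$ with $v\in E_j$. Let $|J|^+$ be the largest norm of a coefficient with $\chi_j-\alpha\cdot\chi>\beta$. Let $|J|^-$ be the maximum of $\sup|D^rJ|$ and the norms of the other coefficients. Define
$$\|J\|=\max(|J|^+,|J|^-),\qquad \cK=\{J:|J|^-\leq|J|^+\}.$$

\begin{lem}\label{cone}
If $\rho_0$ and $\|\mathcal E\|_{C^r}$ are small, the following hold, uniformly near $f$.
\begin{itemize}
\item[(a)] If $J\in\cK$, then $\cL J\in\cK$ and $\|\cL J\|\geq e^\beta\|J\|$.
\item[(b)] If $\cL J\notin\cK$, then $\|\cL J\|\leq e^{\beta-\eta/2}\|J\|$.
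\item[(c)] $|\cL J(0)|\geq e^\beta|J(0)|$.
\item[(d)] If the $(r-1)$-jet of $J$ vanishes at some point, then $\sup|D^r\cL J|\leq e^{\beta-\eta/2}\sup|D^rJ|$.
\end{itemize}
\end{lem}

\begin{proof}
After rescaling, $\sigma_x^{-1}$ is $C^r$ close to a diagonal linear map, and the matrix in \eqref{recursion} is $C^r$ close to a constant diagonal matrix. This gives (c), because $\beta<\chi_d-2\eta$. In (d), all derivatives of $J$ are bounded by $C\sup|D^rJ|$. Hence the $r$-th derivative is multiplied by at most $e^{\chi_1-r\chi_k+(r+1)\eta}+o(1)\leq e^{\beta-\eta}+o(1)$.

Now write $J$ as its Taylor polynomial plus a remainder. The image of the remainder has zero $(r-1)$-jet at $0$ and obeys the previous estimate. Up to an error $o(1)\|J\|$ in $C^r$, the image of the polynomial is obtained by multiplying each coefficient by a factor of modulus between $e^{\chi_j-\alpha\cdot\chi-r\eta}$ and $e^{\chi_j-\alpha\cdot\chi+r\eta}$. Therefore
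$$|\cL J|^+\geq e^{\beta+\eta}|J|^+-o(1)\|J\|,\qquad |\cL J|^-\leq e^{\beta-\eta}|J|^-+o(1)\|J\|,$$
which gives (a) and (b).
\end{proof}

Fix such a $\rho_0$. In what follows $\rho>0$ is so small that the ball $\{|t|\leq\rho_0\}$ parametrizes a disk containing $\cW^{uu}(x,4\rho)$. For $o\in M$, the \emph{plaque} $P(o)$ is the closure of $\cW^{uu}(o,\rho)$.

\begin{df}
Let $x\in\Lambda$. A \emph{Jacobi field of level $i$} is a section $J$ of $TM/F_i$ along $\cW^{uu}(x)$ whose pull-backs $J_{-n}=Df^{-n}J$, read in the charts at $f^{-n}x$, satisfy $\|J_{-n}\|=O(e^{-\beta n})$ as $n\to\infty$.
\end{df}

This notion does not depend on the charts or on the choice of $x$ in the leaf. It involves only the dynamics near the backward orbit of $x$.

\begin{lem}\label{jacobi}
\begin{itemize}
\item[(a)] The Jacobi fields of level $i$ along a leaf form a vector space of dimension at most some $m_0=m_0(r,d)$. A nonzero one is nonzero at Lebesgue almost every point of the leaf.
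\item[(b)] If $J$ is a Jacobi field, then $J_{-n}\in\cK$ for all $n\geq0$.
\item[(c)] Let $g_n\to f$ in $C^{r_0}$, and let $x_n\in\Lambda_{g_n}$ converge to $x$. For $0\leq l\leq l_n$, where $l_n\to\infty$, let $J^n_{-l}\in\cK$ be fields at $g_n^{-l}x_n$ related by \eqref{recursion}. Suppose that $\|J^n_0\|=1$, and that $\mathcal E\to0$ for each fixed $l$. Then a subsequence of $J^n_0$ converges in $C^{r-1}$ to the restriction of a Jacobi field along $\cW^{uu}(x)$, of norm $1$.
\end{itemize}
\end{lem}

\begin{proof}
Suppose that the $(r-1)$-jet of $J$ vanishes at a point. The backward iterates of that point eventually lie in the domains of our charts. For large $n$, Lemma \ref{cone}(d) gives
$$\sup|D^rJ_{-n}|\leq e^{(\beta-\eta/2)l}\|J_{-n-l}\|\longrightarrow0\quad(l\to\infty).$$
So $J_{-n}=0$ for large $n$, and $J=0$. This bounds the dimension. It also completes (a), because the $(r-1)$-jet of a $C^{r-1}$ function vanishes at almost all of its zeros.

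If $J_{-n}\notin\cK$, then no earlier pull-back is in $\cK$. By Lemma \ref{cone}(b), $\|J_{-n-l}\|\geq e^{(\eta/2-\beta)l}\|J_{-n}\|$, which contradicts the definition. This proves (b).

In (c) we have $\|J^n_{-l}\|\leq e^{-\beta l}$ by Lemma \ref{cone}(a). The Arzel\`a--Ascoli theorem gives limits $J_{-l}$ with the same bounds, related by \eqref{recursion} with $\mathcal E=0$, and with $|J_0|^+=1$.
\end{proof}

\subsection{Twisted blenders}
At points of $\Lambda$, let $\pi:TM/F_i\to E_{i+1}$ be the projection along $E_{i+2}\oplus\dots\oplus E_d$. Points $y_1,\dots,y_m\in\Lambda$ on a common plaque are \emph{twisting} if, for each $k\leq i<u$, no nonzero Jacobi field of level $i$ satisfies $\pi J(y_1)=\dots=\pi J(y_m)=0$. By Lemma \ref{jacobi}(b) and (c), this is an open condition on the diffeomorphism and the points.

\begin{df}[Twisted blender]\label{blender}
Let $\Lambda$ be a narrow horseshoe, and let $U$ be an isolating neighbourhood containing its $4\rho$-neighbourhood. Let $N\geq1$ and $G=f^N$. Let $O$ and $T_j$, with \emph{labels} $j\in\{1,\dots,m,+,-\}$, be nonempty open sets such that $\ol{T_+}\cap\ol{T_-}=\emptyset$ and $f^l(\ol{T_j})\subset U$ for $0\leq l\leq N$. These data form a \emph{twisted blender} if:
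\begin{itemize}
\item[(B1)] for every $o\in\ol O$ and every label $j$, there is $o'\in O$ with $G^{-1}P(o')\subset\cW^{uu}(o,\rho)\cap T_j$;
\item[(B2)] for every $o\in\ol O$, any points $y_j\in P(o)\cap\ol{T_j}\cap\Lambda$, $1\leq j\leq m$, are twisting;
\item[(B3)] for each $k<i\leq u$ there is $\kappa_i$ such that $\log\|DG|_{E_i}\|-\kappa_i$ is positive on one of the sets $\ol{T_\pm}\cap\Lambda$ and negative on the other.
\end{itemize}
The blender is \emph{global} if every leaf of $\cW^{uu}$ has a forward iterate that meets $O$.
\end{df}

For a global blender, compactness bounds both the iterate and the distance along the leaf needed to reach $O$. By repeated use of (B1), every strong unstable disk of a fixed large radius then meets $W^s(\Lambda)$. This is the sense in which the definition strengthens the SH-Saddle property.

\begin{thm}\label{isopen}
If some data form a twisted blender for $f$, the same data (with $\Lambda_g$ in place of $\Lambda$) form one for every $g$ that is $C^{r_0}$ close to $f$. A global blender remains global.
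\end{thm}

\begin{proof}
Plaques depend continuously on the point and the diffeomorphism. So (B1) and globality are open, by compactness of $\ol O$ and $M$. Conditions (B2) and (B3) are open conditions imposed on compact sets which vary upper semicontinuously.
\end{proof}

Compactness has two further consequences. In (B1), the point $o'$ can be taken in a fixed compact subset of $O$. In (B2), there is $c>0$ such that
\begin{equation}\label{twist}
\max_{1\leq j\leq m}|\pi J(y_j)|\geq c\|J\|
\end{equation}
for all Jacobi fields, the norm being taken in the chart at any point of $P(o)\cap\Lambda$.

\section{A criterion for robust minimality}\label{scriterion}

In this section $f$ has a twisted blender. A \emph{chain} is a sequence of plaques $P_n=P(o_n)$, with $o_n\in\ol O$, and of labels $j_n$, such that $G^{-1}P_{n+1}\subset P_n\cap\ol{T_{j_n}}$. A chain that is infinite to the right determines a unique point $x$ with $G^nx\in P_n$. Let $X$ be the set of points determined by bi-infinite chains. It is a compact $G$-invariant subset of $\Lambda$. By (B1), a chain can be continued from any of its plaques with arbitrary labels. If $y_n$ is determined by a chain starting at index $0$, then $G^ny_n$ accumulates on $X$ as $n\to\infty$.

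\subsection{Configurations of leaves}
Fix $k\leq i<u$, and write $E=E_{i+1}$ and $\kappa=\kappa_{i+1}>0$. On $W^u_{loc}(x)$, $x\in\Lambda$, take a continuous family of $C^2$ coordinates
\begin{equation}\label{coordinates}
(a,p,q)\in F_i\oplus E\oplus(E_{i+2}\oplus\dots\oplus E_u),
\end{equation}
tangent to the identity at $x$. We choose them so that the leaves of $\cW^i$ are the level sets of $(p,q)$, and those of $\cW^{i+1}$ are the level sets of $q$. Then $f$ acts on local leaves of $\cW^i$ by
\begin{equation}\label{action}
p\mapsto Df\,p+O(|p|^2+|q|^2),\qquad q\mapsto Df\,q+O(|q|^2).
\end{equation}

On $\{q=0\}$ this is a one dimensional expansion, so it can be linearized in the usual way. The limit $\xi_x=\lim Df^n\circ p\circ f^{-n}$ defines a submersion $\xi_x:\cW^{i+1}(x)\to E(x)$ whose fibers are the leaves of $\cW^i$. It satisfies $\xi_{fx}\circ f=Df\circ\xi_x$, and it depends continuously on $x$ in the $C^1$ topology on compact sets. For $y\in\cW^{uu}(x)\cap\Lambda$ the same formula gives $\xi_x=H\circ\xi_y$, where $H=D\xi_x(y)|_{E(y)}$ is linear. For $w\in E(x)$ we call $w_y=H^{-1}w$ the \emph{slide} of $w$ to $y$. Slides within a plaque change norms by a bounded factor.

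Let $Y\subset\R$ be finite, $x\in X$ and $0\neq w\in E(x)$. A closed set $K$ \emph{carries $Y$ at $(x,w)$} if $\xi_x^{-1}(Yw)\subset K$. This property is closed in $(x,w)$, invariant under slides and equivariant under $G$.

\begin{lem}\label{steering}
There is $C_0$ such that for every $A\geq1$ there are $A'$ and $n_0$ with the following property. Let $x\in X$ have chain $(P_n)$, let $w\in E(x)$ and $\e>0$ satisfy $A^{-1}\leq|w|/\e\leq A$, and let $j$ be a label. Then there is $y\in X\cap P_0\cap\ol{T_j}$ such that $e^{-n\kappa}|DG^nw_y|/\e$ lies in $[1/A',A']$ for all $n\geq0$, and in $[1/C_0,C_0]$ for all $n\geq n_0$.
\end{lem}

\begin{proof}
Keep the chain up to $P_0$, put $j_0=j$, and continue it one step at a time. Once $P_0,\dots,P_n$ are chosen, bounded distortion determines $S_n=\log(e^{-n\kappa}|DG^nw_y|/\e)$ up to a constant $C$, whatever the later choices are. By (B3) we can choose $j_n\in\{+,-\}$ so that $S_{n+1}-S_n$ and $S_n$ have opposite signs whenever $|S_n|>C$. The modulus of this increment lies between two positive constants. The lemma follows.
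\end{proof}

We say that $y$ is obtained by \emph{steering} at size $\e$. A pair $(x,w)$ is \emph{$\e$-balanced} if
\begin{equation}\label{balanced}
C_0^{-1}\e\leq e^{n\kappa}|DG^{-n}w|\leq C_0\,\e\qquad\text{for all }n\geq0.
\end{equation}

\subsection{The drift}
The next lemma is the main step.

\begin{lem}\label{drift}
There is $C_1\geq1$ with the following property. Let $Y$ be finite, and let $\e$ be small enough in terms of $\max_{s\in Y}|s|$. If $K$ carries $Y$ at an $\e$-balanced pair, then it carries $Y\cup Y'$ at an $\e$-balanced pair, where $Y'$ is within Hausdorff distance $1/(2C_1)$ of $Y+b$ for some $b$ with $C_1^{-1}\leq|b|\leq C_1$.
\end{lem}

\begin{proof}
Put $\e_n=\e e^{-n\kappa}$.

\smallskip\noindent\textbf{Step 1: two nearby copies.}
Let $(x_0,w_0)$ be the given pair. For $n\geq1$, steer $(G^{-n}x_0,DG^{-n}w_0)$ at size $\e_n$. Choose the label in $\{+,-\}$ so that the new point is at distance at least $c$ from $G^{-n}x_0$. Applying $G^n$, we get a pair $(x_n,w_n)$ at which $K$ carries $Y$. It satisfies \eqref{balanced} with a larger uniform constant in place of $C_0$.

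If $n-n'$ is large, then $G^{-n}x_{n'}$ is very close to $G^{-n}x_0$, so $d(G^{-n}x_n,G^{-n}x_{n'})\geq c/2$. By compactness we obtain two sequences of such pairs, written $(x,w)$ and $(x',w')$ without index, which have the same limit and whose backward orbits move $c/2$ apart. From now on, limits and $o(1)$ refer to these sequences, and we pass to subsequences freely.

\smallskip\noindent\textbf{Step 2: a stopping time.}
Fix $\rho_1<c/2$ so small that Lemma \ref{cone} applies to pairs of points at distance at most $\rho_1$. Let $n_*$ be the largest integer such that $d(f^{-l}x,f^{-l}x')\leq\rho_1$ for $0\leq l\leq n_*$. Then $n_*\to\infty$, and by hyperbolicity
\begin{equation}\label{close}
d(f^{-l}x,f^{-l}x')\leq C\big(e^{-cl}d(x,x')+e^{-c(n_*-l)}\big).
\end{equation}
Write $J_{-l}=J_{f^{-l}x,f^{-l}x'}$. The points $f^{-n_*}x$ and $f^{-n_*}x'$ converge to distinct points of one local stable manifold. So $|J_{-n_*}(0)|$ is bounded below, while $\|J_{-n_*}\|$ is bounded above. Lemma \ref{cone}(c) gives
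\begin{equation}\label{lower}
\|J_{-l}\|\geq|J_{-l}(0)|\geq c\,e^{\beta(n_*-l)}.
\end{equation}
Comparing this with Lemma \ref{cone}(b), we see that $J_{-l}\in\cK$ as soon as $n_*-l$ exceeds a constant.

Let $n\geq0$ be the least integer with $\|J_{-nN}\|\geq\e_n$. By \eqref{lower} it exists and $n_*-nN\to\infty$. Also $n\to\infty$, since $d(x,x')\to0$. Put $J=J_{-nN}$. Lemma \ref{cone}(a) and the choice of $n$ give
\begin{equation}\label{size}
\e_n\leq\|J\|\leq e^{\kappa-\beta N}\e_n .
\end{equation}
Denote by $(\bar x,\bar w)$ and $(\bar x',\bar w')$ the images of our pairs under $G^{-n}$. By \eqref{close} and the H\"older continuity of $E$, we have $d(\bar x,\bar x')\to0$ and $\bar w'=\bar w+o(\e_n)$ in local coordinates.

\smallskip\noindent\textbf{Step 3: twisting.}
Steer $(\bar x,\bar w)$ at size $\e_n$ with each of the labels $1,\dots,m$, starting from the same chain. By Lemma \ref{jacobi}(c), $J/\|J\|$ converges to a Jacobi field of norm $1$. By \eqref{twist} and \eqref{size}, one of the $m$ points obtained, say $y=\psi_{\bar x}(t,0,0)$, satisfies
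$$\pi J(y)=(b+o(1))\,w_y,\qquad C_1^{-1}\leq|b|\leq C_1 .$$
Here $w_y$ is the slide of $\bar w$, and $C_1$ depends only on the blender.

The point $y'=\psi_{\bar x}(t,0,J(t))$ lies on $\cW^i(\bar x')$. Let $\hat y\in\Lambda$ be the intersection of $W^s_{loc}(y)$ and $W^u_{loc}(\bar x')$. The points $y,y',\hat y$ are within $C\e_n$ of each other. For $s\in Y$, the leaf $L_s=\xi_{\bar x'}^{-1}(s\bar w')$ is contained in $G^{-n}K$. We have $\xi_{\bar x'}(y')=0$, and $D\xi_{\bar x'}(y')$ is $o(1)$ close to $D\xi_{\bar x}(y)$. So $L_s$ passes through a point $y'+sw_y+o(\e_n)$. Hence, in the coordinates \eqref{coordinates} at $\hat y$, this leaf is given by
$$p_0=(b+s+o(1))\,w_y,\qquad |q_0|\leq C\e_n .$$
Here and below we identify the lines $E$ along the forward orbits of $y$ and $\hat y$. Their accumulated expansions differ by a factor $1+o(1)$, uniformly in time.

\smallskip\noindent\textbf{Step 4: return to time zero.}
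Let $\ell_l=|Df^lw_y|$. By steering, $\ell_{nN}\leq C_0\e$. Since $E$ is uniformly expanded, $\sum_{l\leq nN}\ell_l\leq C\e$. Let $(p_l,q_l)$ be the coordinates of $f^l(L_s)$ at $f^l\hat y$. The line $E$ dominates the directions of $q$. So, for small $\e$, induction with \eqref{action} gives
$$|q_l|\leq Ce^{-cl}\ell_l,\qquad p_l=\big(b+s+O(\e)+o(1)\big)Df^lw_y\qquad(0\leq l\leq nN).$$
Indeed the relative error committed at step $l$ is $O(\ell_l)$. The implied constants depend only on the blender and on $\max_{s\in Y}|s|$.

Let $(z,w_z)$ be the limit of $(G^ny,DG^nw_y)$. It is $\e$-balanced by Lemma \ref{steering}, and $K$ carries $Y$ at it. Moreover $G^n\hat y\to z$ and $q_{nN}\to0$. So the leaves $G^nL_s\subset K$ accumulate on a leaf of $\cW^i$ inside $\cW^{i+1}(z)$, with $p=(b+s+O(\e))w_z$. Since $\xi_z=p+O(|p|^2)$, the lemma follows for small $\e$.
\end{proof}

\begin{prop}\label{onemore}
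If a closed set contains $\cW^i(x)$ for some $x\in X$, then it contains $\cW^{i+1}(z)$ for some $z\in X$.
\end{prop}

\begin{proof}
Let $\mathcal F$ be the family of closed sets satisfying the hypothesis. It is invariant under $G^{\pm1}$. For every $\e$, each $K\in\mathcal F$ carries $\{0\}$ at an $\e$-balanced pair. To see this, steer a vector of norm $\e e^{-n\kappa}$ at $G^{-n}x$, apply $G^n$, and let $n\to\infty$.

Fix $\ell$ and apply Lemma \ref{drift} $\ell$ times, with $\e$ small in terms of $\ell$. Every $K\in\mathcal F$ then carries, at an $\e$-balanced pair, a set $Y\ni0$ with diameter at least $\ell/(2C_1)$ and gaps at most $2C_1$. Take $\e=\ell^{-1/2}e^{-n\kappa}$ with $n$ large, and apply this to $G^{-n}K$. After steering and applying $G^n$, we find that $K$ carries such a set at a pair $(z,w)$ with $|w|$ comparable to $\ell^{-1/2}$. As $\ell\to\infty$, the diameter of $Yw$ tends to infinity and its gaps tend to zero. Hence every $K\in\mathcal F$ contains a \emph{half leaf} $\xi_z^{-1}(I)$, where $z\in X$ and $I\subset E(z)$ is a half line issuing from $0$.

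Apply this to $G^{-n-1}K$, and use (B1) once. We find that $G^{-n}K$ contains a half leaf whose boundary contains a plaque $P(o')$ meeting $X$, with $o'$ in a fixed compact subset of $O$. Move $o'$ a small definite distance into the half leaf, to a point $o\in O$. Then $G^{-n}K$ contains the $c$-neighbourhood of $P(o)$ in its $\cW^{i+1}$ leaf, with $c$ independent of $n$.

Let $y_n$ be determined by a chain starting at $P(o)$. Its whole orbit lies in $U$, so $y_n\in\Lambda$. The set $K$ contains a ball about $G^ny_n$ in $\cW^{i+1}(G^ny_n)$ whose radius tends to infinity. Any accumulation point $z$ of $G^ny_n$ is as required.
\end{proof}

\begin{thm}[Robust minimality criterion]\label{criterion}
Suppose that $f$ has a global twisted blender with horseshoe $\Lambda$, and let $g$ be $C^{r_0}$ close to $f$. Then the closure of every leaf of $\cW^{uu}_g$ contains the unstable manifold of a point of $\Lambda_g$. If $W^u(\Lambda_g)$ is dense in $M$, then $\cW^{uu}_g$ is minimal.
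\end{thm}

\begin{proof}
By Theorem \ref{isopen} we may take $g=f$. Let $K$ be a nonempty closed union of leaves. The blender is global, so infinitely many negative iterates of $K$ meet $O$. Hence there is $j$ such that $G^{-n}(f^jK)$ contains a plaque $P(o)$, $o\in O$, for infinitely many $n\geq0$. Following chains from these plaques shows that $f^jK$ meets $X$. So it contains $\cW^k(x)$ for some $x\in X$. Proposition \ref{onemore}, applied for $i=k,\dots,u-1$, gives the first statement.

Now take $K$ minimal for inclusion. Finitely many iterates of the closure of one unstable manifold of $\Lambda$ cover $\ol{W^u(\Lambda)}=M$. So $K$ has nonempty interior. This interior is a union of leaves, so it equals $K$ by minimality. As $M$ is connected, $K=M$.
\end{proof}

\section{Random perturbations}\label{srandom}

We work in a compact part of a chart, which sends the volume to Lebesgue measure in the conservative case. For a measurable set $S$, put
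$$\theta^\gamma_S(y)=\frac{\vol(S\cap B(y,\gamma))}{\vol B(y,\gamma)} .$$
The next lemma says that one small perturbation makes a plaque almost hit $S$ whenever a random translate of it has a fair chance to do so.

\begin{lem}\label{random}
Fix $R\geq2$, $L\geq1$ and $m\geq1$. Let $\delta$ be small enough, uniformly on a $C^2$ neighbourhood of $f$, and put $\gamma=\delta^{R+1}$. Let $V$ be a compact set in the chart, let $S_1,\dots,S_m$ be measurable, and let $\varrho>0$ be below a fixed small constant.

Then there is a $C^\infty$ volume preserving diffeomorphism $\tau$, supported within $C\delta$ of $V$ and $C\delta$ close to the identity in $C^R$, such that $g=f\circ\tau$ has the following property. For $x\in M$ let
$$D=\cW^{uu}_g(x,\varrho),\qquad D^*=(D\cap V)\setminus\bigcup_{l\geq1}B(g^{-l}x,3\varrho\lambda^l).$$
If $\int_{D^*}\theta^\gamma_{S_j}\geq\delta^{1/4}$, then $\tau(D)$ meets the open $\delta^L$-neighbourhood of $S_j$.
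\end{lem}

\begin{proof}
Take the cubes $Q$ of a grid of side $\delta$ that meet the $\delta$-neighbourhood of $V$. For $|v|\leq\gamma$, let $\tau_{Q,v}$ be the time one map of a divergence free field supported in $3Q$ and equal to $v$ on $2Q$. Its $C^R$ size can be taken at most $C\gamma\delta^{-R}=C\delta$. Choose independent vectors $v_Q$, equal to $0$ with probability $1/2$ and uniform in $B(0,\gamma)$ otherwise. Let $\tau$ be the composition of the $\tau_{Q,v_Q}$, ordered in boundedly many classes with disjoint supports.

The value $\tau(y)$ depends only on the cubes within $C\delta$ of $y$. If $y\in Q$, then with probability at least $c$ all these cubes other than $Q$ have zero vector. Hence
\begin{equation}\label{hit}
\mathbb P\big(\tau(y)\in S_j\big)\geq c\,\theta^\gamma_{S_j}(y).
\end{equation}

Fix $x$ and $j$. Let $\Delta$ be the ball of radius $\varrho$ about $x$ in $g^n(\cW^{uu}_f(g^{-n}x))$. By (P1) we can take $n=O(\log1/\delta)$ so that $\Delta$ is $\delta^{L+R+2}$ close to $D$. For $l=1,\dots,n$ in turn, reveal the vectors needed to compute $g^{-l}x$, and then those of all cubes within $C\delta$ of $B(g^{-l}x,\varrho\lambda^l)$. This determines $\Delta$. Conditionally on what has been revealed, the other vectors are still independent with the same law.

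Let $\Delta^*$ consist of the points of $\Delta$ which lie in one of our cubes and at which $\tau$ depends on no revealed vector. Suppose that $\int_{\Delta^*}\theta^\gamma_{S_j}\geq\delta^{1/2}$. Each cube meets $\Delta$ in measure at most $C\delta^k$. So there are $C\delta$-separated points $y_1,y_2,\dots$ of $\Delta^*$ with $\sum_l\theta^\gamma_{S_j}(y_l)\geq c\delta^{-1/2}$. Their images under $\tau$ are conditionally independent. By \eqref{hit}, the conditional probability that $\tau(\Delta)$ misses $S_j$ is at most $\exp(-c\delta^{-1/2})$. So, for any fixed $L'$, some $\tau$ avoids all these failures for all $j$ and all $x$ in a $\delta^{L'}$-net of $M$.

Finally, let $x$ be arbitrary and let $x'$ be the nearest point of the net. For $L'$ large, their first $n$ backward iterates are $\delta$ close. By (P1), the disk $\Delta$ of $x'$ is also $2\delta^{L+R+2}$ close to the disk $D$ of $x$. Points of $D^*$ correspond to points of $\Delta^*$, except near those balls whose radius is $O(\delta)$. The exceptional part has measure at most $Cn\delta$. Since $\theta^\gamma_{S_j}$ is $C/\gamma$-Lipschitz, the hypothesis on $D^*$ implies $\int_{\Delta^*}\theta^\gamma_{S_j}\geq\delta^{1/2}$. Thus $\tau(\Delta)$ meets $S_j$, and the lemma follows.
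\end{proof}

Our first use of this lemma is to make a blender global. We need the following property.
\begin{itemize}
\item[(E)] For every nonempty open set $O$, the volume of $\{x:f^lx\notin O\text{ for }1\leq l\leq n\}$ decays exponentially in $n$.
\end{itemize}

\begin{lem}\label{E}
Property \textup{(E)} holds for $C^2$ transitive Anosov diffeomorphisms, and for $C^2$ accessible volume preserving partially hyperbolic diffeomorphisms.
\end{lem}

\begin{proof}
The Gibbs $u$-states of a strong unstable bundle form a compact convex set $\cG^u$, and their supports are unions of leaves \cite[\S11.2]{BDV}. Let $\varphi$ be continuous and $\e>0$. By \cite[Theorem D]{CYZ}, the points whose $n$-th Birkhoff average of $\varphi$ is $\e$ away from $\{\int\varphi\,d\mu:\mu\in\cG^u\}$ have exponentially small volume. By convexity and compactness, the same holds for the points whose $n$-th empirical measure lies outside a given neighbourhood of $\cG^u$.

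In the Anosov case, use the full unstable bundle. Then $\cG^u$ consists of the SRB measure, which has full support, and (E) follows.

In the conservative case, apply this also to $f^{-1}$, with its set of Gibbs states $\cG^s$. Reading an orbit segment from its last point preserves volume. So outside a set of exponentially small volume, the empirical measures are close to both $\cG^u$ and $\cG^s$, hence to $\cG^u\cap\cG^s$. By accessibility all measures in this compact set have full support, and (E) follows.
\end{proof}

\begin{prop}\label{global}
Let $\cU$ be an open subset of $\Diff^\infty(M)$ or $\Diff^\infty_{\vol}(M)$ whose elements satisfy \textup{(E)} and have a strong unstable bundle of dimension $k$. Let $O\neq\emptyset$ be open. Then for a dense set of $g\in\cU$, every leaf of $\cW^{uu}_g$ has a forward iterate that meets $O$.
\end{prop}

\begin{proof}
Let $\Gamma_g$ be the union of the leaves with no such iterate. It is compact and upper semicontinuous in $g$, so it is continuous on a residual set. Let $f$ be a continuity point and suppose that $\Gamma_f\neq\emptyset$. Choose a nonperiodic point $z\in\Gamma_f$ and a large integer $l_0$. Choose a small disk $\Sigma$ centered at $z$ and tangent there to $E^{cs}$, such that the doubled disk $2\Sigma$ is disjoint from its first $l_0$ iterates.

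Fix $R$, and let $\delta$ be small. Put $\gamma=\delta^{R+1}$ and $\varrho=\delta^{1/(8k)}$. Let $V$ and $V'$ be the closed $\varrho$- and $3\varrho$-neighbourhoods of $\Sigma$. Let $O'$ be a ball with closure in $O$. By (E) there is $n=O(\log1/\delta)$ such that the points avoiding $O'$ at times $1,\dots,n$ have volume at most $\gamma^{d+1}$. Let $S$ be the set of points which visit $O'$ at one of these times and avoid $V'$ at all of them. Apply Lemma \ref{random} to $S$, with $L$ so large that $\|Df\|^n\delta^L\leq\delta$.

Let $x\in\Sigma$, and let $\Delta$ be a translate of $D=\cW^{uu}_g(x,\varrho)$ by a vector of norm at most $\gamma$. For $1\leq l\leq l_0$, the disk $f^l(\Delta)$ misses $V'$. For $l>l_0$, extend $\Delta$ to radius $C\varrho$. The set $f^l(\Delta)\cap V'$ is covered by $C\varrho$-balls about the points where the iterated disk crosses $2\Sigma$, and these points are uniformly separated inside that disk. Compare these balls with the concentric ones of radius $\min(\lambda^{-l}\varrho,c)$. By (P2), the proportion of $\Delta$ that lands in $V'$ at time $l$ is at most $C(\lambda^l+\varrho)$, with $C$ independent of $l_0$. Summing over $l_0<l\leq n$, at least half of $\Delta$ avoids $V'$ at all these times.

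Averaging over the translates gives $\int_D\theta^\gamma_S\geq|D|/3$, where $|D|$ is the volume of $D$. The balls in the definition of $D^*$ miss $D$ for $l\leq l_0$, so $|D\setminus D^*|\leq C\lambda^{l_0}|D|$. Hence $\int_{D^*}\theta^\gamma_S\geq|D|/4\geq\delta^{1/4}$. Therefore some $y\in D$ has $\tau(y)$ within $\delta^L$ of $S$. The $f$-orbit of $\tau(y)$ avoids the support of $\tau$ at times $1,\dots,n$. So it agrees there with the $g$-orbit of $y$, which therefore meets $O$.

Thus $\Gamma_g\cap\Sigma=\emptyset$, and $\Gamma_g$ misses a ball about $z$ that does not depend on $R$ or $\delta$. Since $g$ can be taken arbitrarily $C^\infty$ close to $f$, this contradicts continuity at $f$.
\end{proof}

\section{Proof of Theorems \ref{A} and \ref{B}}\label{sproof}

\subsection{Construction of twisted blenders}
We use two results from \cite[Theorems 3.2 and 3.3]{ACW1}. The second is a version of a theorem of Katok.
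\begin{itemize}
\item[(H1)] Let $\Lambda$ be a horseshoe of a $C^R$ diffeomorphism and let $\e>0$. There is an arbitrarily $C^R$ small perturbation with a horseshoe that is $\e$ close to $\Lambda$, has entropy greater than $h_{top}(\Lambda)-\e$, and has a dominated splitting into lines. The perturbation can be taken conservative if the diffeomorphism is.
\item[(H2)] Let $\mu$ be an ergodic hyperbolic measure with positive entropy of a $C^2$ diffeomorphism and let $\e>0$. There is a horseshoe that is $\e$ close to the support of $\mu$ and has entropy greater than $h(\mu)-\e$. It has a dominated splitting with the dimensions of the Oseledets splitting of $\mu$, and the uniform exponential rates on each bundle are within $\e$ of the corresponding exponent.
\end{itemize}
The perturbation in (H1) can be taken $C^\infty$, by applying it with $R+1$ and smoothing (see \cite{Ze} for the conservative case).

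For a horseshoe, let $\mathsf h(\Lambda)$ be the maximum of $\int\log|\det Df|_{E^u}|\,d\mu$ over its invariant probability measures. Its \emph{defect} is $\mathsf h(\Lambda)-h_{top}(\Lambda)$.

\begin{prop}\label{construction}
Let $f_0\in\Diff^\infty(M)$ have a strong unstable bundle, and let $\chi>0$ and $R\geq r_0$. There is $\e>0$ with the following property. Suppose that $f\in\Diff^\infty(M)$ is $C^2$ close to $f_0$ and has a horseshoe $\Lambda_0$ with defect less than $\e$, all of whose Lyapunov exponents have modulus greater than $\chi$. Then $f$ is a $C^R$ limit of $C^\infty$ diffeomorphisms with a twisted blender whose horseshoe lies in the continuation of $\Lambda_0$. They can be taken conservative if $f$ is.
\end{prop}

The hypotheses on $\Lambda_0$ are $C^1$ open. In the proof we keep the name $f$ after each preliminary perturbation. The number $\e$ is fixed by \eqref{eps1} and \eqref{eps2}.

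\begin{proof}
\textbf{Step 1: a narrow horseshoe and its coding.}
Apply (H1) to $\Lambda_0$. The measure of maximal entropy of the new horseshoe has distinct nonzero exponents $\chi_j$. The interval $(\chi_1-r\chi_k,\chi_d)$ is nonempty by the choice of $r$. Choose $\beta$ in it, different from all $\chi_j-\alpha\cdot\chi$ with $|\alpha|\leq r$, and then choose $\eta$ small. By (H2) and local maximality we get a narrow horseshoe $\Lambda\subset\Lambda_0$ with defect less than $\e$.

After perturbing the derivative along a periodic orbit, $\Lambda$ contains periodic points $p,q$ whose exponents along $E_i$ differ for every $i\leq u$. Put $\mathsf h=\mathsf h(\Lambda)$. Choose a horseshoe $\Lambda'\subsetneq\Lambda$ containing $p$ and $q$, with entropy greater than $\mathsf h-\e$. Choose a point $z\in\Lambda\setminus\Lambda'$ homoclinic to the orbit of $p$.

Code $\Lambda$ by a Markov partition so fine that the symbol of $z$ does not occur in $\Lambda'$ and occurs only once in the itinerary of $z$. The \emph{boxes} are the $\rho_2$-neighbourhoods of the rectangles. We take $\rho_2$ so small that they have disjoint closures and their union $U$ isolates $\Lambda$, and then take $\rho\ll\rho_2$. All further perturbations are supported in the box of $z$. For an admissible word $\omega$, let $[\omega]\subset M$ be the set of points whose $f$-orbit follows the corresponding boxes of half size.

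Write the itinerary of $z$ as $p^\infty\wb\,.\,\wa\,p^\infty$, with $\wa,\wb$ so long that the cylinder $\wb.\wa$ has diameter much smaller than $\rho$. A \emph{loop} is a word $\omega$ such that $p^\infty\omega p^\infty$ is an itinerary of $\Lambda'$. Lengths of loops will be multiples of a suitable fixed integer. For large $n$ there are at least $e^{n(\mathsf h-\e)}$ loops of length $n$. The unstable Jacobian along a word of length $n$ is at most $Ce^{n(\mathsf h+\e)}$.

We also use the usual volume estimate \cite{Bo}. Let $\Delta$ be $W^u_{loc}(z)$, or an affine disk parallel to $E^u(z)$ which passes near $z$ and crosses its box. If $\omega$ begins with $\wa$, then $\Delta\cap[\omega]$ has diameter at most $Ce^{-\chi|\omega|}$. Its volume in $\Delta$ is comparable to the inverse of the unstable Jacobian along $\omega$.

\smallskip\noindent\textbf{Step 2: twisting points.}
Let $Z_n\subset W^u_{loc}(z)$ be the set of points with itinerary $p^\infty\wb.\wa\omega p^\infty$, where $\omega$ is a loop of length $n$. By the volume estimate, its $Ce^{-\chi n}$-neighbourhood in $W^u_{loc}(z)$ has volume at least $ce^{-2\e n}$. The foliation $\cW^{uu}$ is $C^1$ in this manifold. By Fubini's theorem there are a plaque $D$ centered at a point of $Z_n$, and a set $A\subset D$ of volume at least $ce^{-2\e n}$, all of whose points are within $Ce^{-\chi n}$ of $Z_n$. Put $\varrho=e^{-3\e n}$, and require
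\begin{equation}\label{eps1}
3(R+1)\e<\chi .
\end{equation}
Then any $y\in A$ can be sent to a point $y^*\in Z_n$ by a conservative diffeomorphism $\tau$ supported in $B(y,\varrho)$, which tends to the identity in $C^R$ as $n\to\infty$. Moreover $D\tau(y)$ can be any matrix of determinant one sufficiently close to the identity.

Make such perturbations in disjoint balls and replace $f$ by $f\circ\tau$. The strict past of $D$ and the strict futures of the points $y^*$ avoid the supports. So the plaque $D$, and the bundles $F_i$ and the Jacobi fields along it, are unchanged. Each chosen point $y$ now belongs to $\Lambda$ and has the itinerary of $y^*$. Its space $E_{i+2}\oplus\dots\oplus E_d$ is the pull-back by $D\tau(y)$ of the old one at $y^*$. Thus, if $J$ is a Jacobi field of level $i$ with $J(y)\neq0$, we can choose $D\tau(y)$ to make this space transverse to $F_i+\R J(y)$. This means that $\pi J(y)\neq0$.

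We choose the points one by one. Suppose that, at some level, a nonzero Jacobi field $J$ has $\pi J=0$ at all points chosen so far. By Lemma \ref{jacobi}(a) there is $y\in A$ with $J(y)\neq0$, at distance more than $2\varrho$ from those points. We add it as above, and the dimension of the space of such fields drops. After $m\leq dm_0$ steps we have twisting points $y_1,\dots,y_m$. We add two more points $y_\pm$ of $A$ in the same way, with no condition on the derivative. This perturbation is now fixed, and the letter $n$ is free again.

\smallskip\noindent\textbf{Step 3: the return words.}
Twisting is an open condition. So there are a small $C^R$ neighbourhood $\mathcal N$ of $f$, and small balls $B_j$ about the $y_j$ with disjoint closures, with the following property. For $g\in\mathcal N$, any points of $\ol{B_j}\cap\Lambda_g$, $1\leq j\leq m$, on a common plaque are twisting.

Take $\sigma$ much smaller than the radii of these balls. For every family $v=(v_j)$ with $|v_j|\leq4\sigma$, let $\tau_v$ be a conservative diffeomorphism supported in $\bigcup B_j$ and equal to the translation by $v_j$ on $B(y_j,10\sigma)$. For $\sigma$ small we can keep $f\circ\tau_v$ well inside $\mathcal N$.

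Lengthen $\wb$ by copies of the word of $p$. Let $\wa_j$ be initial words of the futures of the $y_j$, of equal length and ending with the word of $p$. Take these words so long that the cylinders $\wb.\wa_j$ have diameter much smaller than $\sigma$, and every plaque centered in $\wb.\wa_+$ passes within $\sigma/2$ of every $y_j$. Then append to $\wa_-$ a loop of length $\ell$ which follows $q$ for all but a bounded time. Append $\ell$ symbols of the itinerary of $p$ to the other $\wa_j$.

Let $n$ be large. By the pigeonhole principle there is a set $\Omega$ of at least $e^{n(\mathsf h-2\e)}$ loops of length $n$ on which the Birkhoff sum of each function $\log\|Df|_{E_i}\|$ is constant up to a bounded error. The \emph{return words} of label $j$ are
$$\wa_j\,\omega\,\omega'\,\wb,\qquad\omega,\omega'\in\Omega .$$
They have a common length $N$, and contain the symbol of $z$ only in the first position.

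Let $g\in\mathcal N$ agree with $f$ outside $\bigcup B_j$. Along a return word the two maps agree after the first step. So the corresponding orbits, and their bundles $E_i$, are exponentially close away from the two ends of the word. Consequently, the values of $\log\|Dg^N|_{E_i}\|$ on return words of labels $+$ and $-$ differ by $\ell(\chi_i(p)-\chi_i(q))$, up to an error bounded independently of $\ell$ and $n$. We fix $\ell$ so large that, for each $i\leq u$, some number $\kappa_i$ strictly separates these two sets of values.

\smallskip\noindent\textbf{Step 4: good plaques.}
Define $\delta$ and $\gamma$ by $\gamma=\delta^{R+1}=e^{-c_0n}$. Here $c_0>0$ is small in terms of $\chi$, $\lambda$ and the exponents in (P1) only. Require
\begin{equation}\label{eps2}
(4dm_0+20)\,\e<c_0/(4R+4).
\end{equation}
Put $S_j=\bigcup_{\omega\in\Omega}[\wa_j\omega]$. By the volume estimate, $\vol(S_j\cap B(y_j,\sigma))\geq ce^{-3\e n}$. For $(\omega',\omega'')\in\Omega^2$, let $o=o(\omega',\omega'')$ be the point with itinerary $p^\infty\omega'\wb.\wa_+\omega''p^\infty$. We call the pair \emph{good} for $v$ if
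\begin{equation}\label{good}
\int_{P(o)\cap B(y_j,\sigma)}\theta^{\gamma/4}_{S_j}(y+v_j)\,dy\geq e^{-4\e n}\qquad\text{for every label }j .
\end{equation}
For fixed $o$ and $j$, this integral is bounded, and its mean over $|v_j|\leq4\sigma$ is at least $ce^{-3\e n}$. So it is at least $e^{-4\e n}$ with probability at least $e^{-4\e n}$. The $v_j$ can be chosen independently. Hence there is $v$ whose set $\cG$ of good pairs satisfies
$$\#\cG\geq e^{-4(m+2)\e n}(\#\Omega)^2 .$$
Fix this $v$, and put
$$S'_j=\bigcup_{\omega\in\Omega}\ \bigcup_{(\omega',\omega'')\in\cG}[\wa_j\,\omega\,\omega'\,\wb\,\wa_+\,\omega''],\qquad \widetilde S_j=(S_j'-v_j)\cap B(y_j,3\sigma).$$

On each affine disk $\Delta$ as in Step 1, the set $S'_j$ fills a proportion at least
$$c\,\#\cG\,e^{-2n(\mathsf h+\e)}\geq c\,e^{-(4m+14)\e n}$$
of each $\Delta\cap[\wa_j\omega]$. The latter sets have diameter much smaller than $\gamma$. By Fubini's theorem, for $y,y'$ near $y_j$ with $|y-y'|\leq\gamma/4$,
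$$\theta^\gamma_{S'_j}(y')\geq c\,e^{-(4m+14)\e n}\,\theta^{\gamma/4}_{S_j}(y).$$
Let $P$ be a $uu$-disk that is $\gamma/4$ close to the plaque $P(o)$ of a good pair. Combining the last inequality with \eqref{good} and \eqref{eps2}, we get for large $n$
\begin{equation}\label{enough}
\int_{P\cap B(y_j,2\sigma)}\theta^\gamma_{\widetilde S_j}\geq2\delta^{1/4}\qquad\text{for every label }j.
\end{equation}

\smallskip\noindent\textbf{Step 5: the blender.}
Apply Lemma \ref{random} to $f\circ\tau_v$, with $V=\bigcup_j\ol B(y_j,2\sigma)$, the sets $\widetilde S_j$, and radius $\rho$. Take $L$, independent of $n$, such that $\|Df\|^N\delta^L\leq e^{-\chi n}$. We obtain $g=f\circ\tau_v\circ\tau$, which lies in $\mathcal N$ for large $n$. Define
$$O=g^N\big(\{y:\ d(\tau(y),\widetilde S_j)<\delta^L\text{ for some }j\}\big).$$
This is a nonempty open set. Let $T_j$ be the set of points of $B_j$ whose $g$-orbit follows a return word of label $j$ and then comes back to the box of $z$, all boxes being taken of radius $3\rho_2/4$.

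Let $x=g^Ny\in\ol O$. The point $\tau_v\tau(y)$ is within $\delta^L$ of some $S'_j$. So its $f$-orbit follows a return word, and $g^ly=f^l(\tau_v\tau(y))$ for $1\leq l\leq N$. By hyperbolicity, $x$ is within $Ce^{-\chi n}$ of the point $o$ of a good pair. The $g$-plaque $D$ of $x$ is the image of a $uu$-disk under $f^{N-1}$. By (P1) and the choice of $c_0$, it is $\gamma/4$ close to the $f$-plaque $P(o)$. So \eqref{enough} applies to $D$.

The balls $B(g^{-l}x,3\rho\lambda^l)$ miss $V$ for $1\leq l<N$. Those with $l\geq N$ remove from $D$ a set of volume at most $C\lambda^N<\delta^{1/4}$. Hence the hypothesis of Lemma \ref{random} holds for every label $j$. We obtain $y'\in D$ with $d(\tau(y'),\widetilde S_j)<\delta^L$, so that $o'=g^Ny'\in O$.

The point $y'$ is within $4\sigma$ of $y_j$, so it lies well inside $D$ and $B_j$. The backward iterates of the plaque of $o'$ have radius at most $\rho\lambda^l\ll\rho_2$. Therefore $g^{-N}P(o')\subset\cW^{uu}_g(x,\rho)\cap T_j$, which is (B1). Conditions (B2) and (B3) were arranged in Step 3.
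\end{proof}

\subsection{Proof of Theorem \ref{A}}
Openness holds by definition. Let $f$ be a $C^\infty$ transitive Anosov diffeomorphism with a strong unstable bundle, and fix $R\geq r_0$. The entropy of its SRB measure is the sum of its positive exponents. Let $\chi$ be half the smallest modulus of its exponents. By (H2), $f$ has horseshoes of arbitrarily small defect whose exponents have modulus greater than $\chi$.

Proposition \ref{construction} gives a twisted blender after a $C^R$ small perturbation. Transitive Anosov diffeomorphisms form an open set. So Lemma \ref{E}, Proposition \ref{global} and Theorem \ref{isopen} make the blender global after a further perturbation. For all nearby diffeomorphisms the unstable manifolds are dense, and Theorem \ref{criterion} shows that $\cW^{uu}$ is robustly minimal. Since $R$ is arbitrary, the theorem follows. \qed

\subsection{Proof of Theorem \ref{B}}
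By Pesin's theory \cite{Pe}, the volume has a hyperbolic ergodic component of positive measure, and it satisfies the entropy formula for both $f$ and $f^{-1}$. Fix a large $R$. By (H2), one horseshoe $\Lambda_0$ satisfies the hypotheses of Proposition \ref{construction} for both $f$ and $f^{-1}$.

These hypotheses are open, and so is the existence of a twisted blender. So two successive conservative $C^R$ small perturbations give twisted blenders for the map and for its inverse, with horseshoes $\Lambda^+$ and $\Lambda^-$ inside the continuation of $\Lambda_0$. By stable accessibility, Lemma \ref{E} and Proposition \ref{global}, two further conservative perturbations make both blenders global.

Take $r_0$ large enough for both $f$ and $f^{-1}$. Let $g$ be any diffeomorphism, conservative or not, that is $C^{r_0}$ close to the resulting map. Every open set contains a strong stable disk, and the backward iterates of this disk become arbitrarily large. The blender of $g^{-1}$ is global, so these iterates meet $W^u(\Lambda^-_g)$. Thus $W^u(\Lambda^-_g)$ is dense. The sets $\Lambda^\pm_g$ lie in one horseshoe, so $W^u(\Lambda^+_g)$ has the same closure. By Theorem \ref{criterion}, $\cW^{uu}_g$ is minimal. Exchanging $g$ and $g^{-1}$ shows that $\cW^{ss}_g$ is minimal too. \qed

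\end{document}
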